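\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\def\F{{\mathbb{F}}}
\def\Z{{\mathbb{Z}}}
\def\C{{\mathbb{C}}}
\def\E{{\mathbb{E}}}
\def\SM{\textsf{SM}}
\def\MAJ{\textsf{MAJ}}
\def\GAF{\textsf{GAF}}
\def\ACC{\textsf{ACC}^0}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Majority of Majorities and the $\log n$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The `$\log n$ barrier' is the problem of finding an explicit function that is hard for polylogarithmically many number-on-the-forehead players, even when they must speak simultaneously. Such a function would lie outside $\ACC$. Babai, G\'al, Kimmel and Lokam \cite{BGKL03} proposed as a candidate the majority of $n$ majorities, each taken over a wide block of the input. Efficient deterministic simultaneous protocols were known only for very narrow blocks \cite{Ham18}.

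In this note we show that the candidate is easy for {\em every} polynomial block width: $O(\log n)$ players can compute it, deterministically and simultaneously, with $O(\log^2 n)$ bits. The number of players is optimal up to a constant factor. The same holds for any polynomial size depth-two circuit with a symmetric gate above symmetric or threshold gates, and for the generalized addressing function of any abelian group. The proof resembles that of Dvir and Edelman \cite{DE17}, which is to pass to a nearby function of lower degree and then split its monomials as in the lemma of Croot, Lev and Pach \cite{CLP17}.
\end{abstract}

\section{Introduction}

Our setting is the number-on-the-forehead model of Chandra, Furst and Lipton \cite{CFL83}, in which each player sees the whole input except for one part. We will mostly use its weakest version, where the players cannot hear each other. Logarithms are in base two.

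\begin{define}[Simultaneous messages]
Let $f$ be a function on $X_1 \times \cdots \times X_k$. In a simultaneous protocol for $f$, player $j$ sees all of $x_1,\ldots,x_k$ except $x_j$ and sends a single message to a referee. The referee sees only the messages and must output $f(x_1,\ldots,x_k)$. We denote by $\SM(f)$ the smallest worst case total length of the messages in a deterministic protocol of this kind.
\end{define}

Babai, Nisan and Szegedy \cite{BNS92} gave explicit functions, with $n$ bits on each forehead, that require $n^{\Omega(1)}$ bits of communication when $k$ is a small constant times $\log n$. Their bounds become trivial once $k$ exceeds $\log n$. Going substantially past this point, even for simultaneous protocols, is the problem known as the {\em $\log n$ barrier}. Much of its interest comes from the following theorem, in which $\ACC$ denotes polynomial size, constant depth circuits with AND, OR, NOT and $\mathrm{MOD}_m$ gates for a fixed $m$.

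\begin{thm}[\cite{Yao90,HG91,BT94}]\label{thm-acc}
For every function $f$ in $\ACC$ on $n$ bits there is a constant $c$ such that $\SM(f) \leq (\log n)^{O(1)}$ for every partition of the input among $k \geq (\log n)^c$ players.
\end{thm}

Since majority is believed to lie outside $\ACC$, it is natural to build a hard function from majority gates. View the input as a $k \times nt$ Boolean matrix whose $j$'th row is on the forehead of player $j$, and cut it into $n$ blocks $B_1,\ldots,B_n$ of $t$ columns each. The {\em majority of majorities} is
$$ \MAJ \circ \MAJ_t(B_1,\ldots,B_n) = \MAJ\big(\MAJ(B_1),\ldots,\MAJ(B_n)\big), $$
where $\MAJ$ outputs one if at least half of its input bits are one. Babai, G\'al, Kimmel and Lokam \cite{BGKL03} gave an efficient protocol for $t=1$ and proposed the same function with wide blocks (say $t = \sqrt{n}$) as a candidate for breaking the barrier.

Later work ruled out narrow blocks. Ada, Chattopadhyay, Fawzi and Nguyen \cite{ACFN15} handled arbitrary inner functions when $t=1$. Chattopadhyay and Saks \cite{CS14} handled arbitrary inner functions on wider blocks, using more than $2^t$ players and either public coins or interaction. For majority one may replace each row of a block by its Hamming weight, and so their method reaches polylogarithmic $t$. Hamoudi \cite{Ham18} gave a deterministic simultaneous protocol for every constant $t$, with a number of players that is doubly exponential in $t$. To our knowledge, the case $t = n^{\Omega(1)}$ was open even for randomized protocols with interaction.

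We show that wide blocks do not help. Below, a {\em symmetric} gate is one whose output depends only on the number of ones among its inputs, and a {\em threshold} gate compares a linear form with arbitrary real weights to a constant.

\begin{thm}\label{thm-main}
There is a constant $C$ for which the following holds. Let $f$ be computed by a depth-two circuit with $s \geq 2$ wires, whose top gate is symmetric and whose bottom gates are symmetric or threshold gates. Then $\SM(f) = O(\log^2 s)$ for every partition of the input among $k \geq C\log s$ players. In particular, for $n \geq 2$ and all $t$,
$$ \SM(\MAJ\circ\MAJ_t) = O(\log^2(knt)) \quad \text{whenever } k \geq C\log(nt).$$
\end{thm}

For $2 \leq t \leq n^{O(1)}$ the number of players is optimal up to the value of $C$. To see this, leave one bit free in each row of a block and fix the others so that exactly $\lceil kt/2\rceil - k$ of them are one. The majority of the block becomes the AND of the free bits. If we also fix $\lceil n/2 \rceil - 1$ whole blocks to one, the top gate becomes an OR. What remains is the negation of set disjointness on at least $n/2$ elements, which requires $\Omega(n/4^k)$ bits by a theorem of Rao and Yehudayoff \cite{RY15}. Thus the cost of $\MAJ\circ\MAJ_t$ falls from polynomial to polylogarithmic at $k = \Theta(\log n)$.

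The method also extends Theorem~\ref{thm-acc}, and applies to depth-two threshold circuits with no bound on the weights in either layer.

\begin{thm}\label{thm-circuits}
Let $f$ be computed by a circuit with $s \geq 2$ wires, and partition its input in any way among $k$ players.
\begin{enumerate}
\item Suppose the circuit is an $\ACC$ circuit on top of one layer of symmetric and threshold gates. If $k \geq (\log 2s)^c$ then $\SM(f) \leq (\log 2s)^{O(1)}$, where the constants depend only on the depth and the modulus.
\item Suppose the circuit has depth two and consists of threshold gates. If $k \geq C \log s$ then $f$ has an interactive public coin protocol with error at most $1/3$ and $O(\log^3 s)$ bits.
\end{enumerate}
\end{thm}

Our last result concerns the {\em generalized addressing function} of an abelian group $\Gamma$ of order $N$. Here player $0$ has a table $A:\Gamma \to \{0,1\}$ on the forehead, players $1,\ldots,k$ have elements $x_1,\ldots,x_k \in \Gamma$, and $\GAF_{\Gamma,k} = A(x_1+\cdots+x_k)$. The lower bound $\Omega(N^{1/k}/k)$ holds for every group, and for $\Gamma = \F_2^m$ there is a protocol with polylogarithmic cost once $k > \log N$ \cite{BGKL03}. For cyclic groups, Ambainis \cite{Amb96}, improving on \cite{PRS97}, obtained cost $N^\eps$ with polylogarithmically many players. We get cost $N^\eps$ with a constant number of players, and polylogarithmic cost with $O(\log N)$ players.

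\begin{thm}\label{thm-gaf}
Let $\Gamma$ be any abelian group of order $N \geq 2$. If $k \geq C\log N$ then $\SM(\GAF_{\Gamma,k}) = O(\log^2 N)$. Moreover, for every $k \geq 64$,
$$\SM(\GAF_{\Gamma,k}) \leq O(k^2\log N)\cdot N^{O(\log k/\sqrt{k})}.$$
\end{thm}

These results eliminate candidates, and leave the barrier itself standing. They say nothing about the quadratic character of a sum of $n$-bit numbers \cite{BNS92}, or about pointer jumping. Our proofs use the fact that a bottom gate depends on a sum of terms, each involving a single player. It would be interesting to know what happens when the terms involve two players, as in a majority of majorities of ANDs of fan-in two. Another question is whether the exponent in Theorem~\ref{thm-gaf} can be lowered to roughly $1/k$.

\subsection{Approximating and splitting}

Croot, Lev and Pach \cite{CLP17} bound the rank of a matrix $P(x+y)$ by splitting the monomials of the polynomial $P(x+y)$ according to which of the two arguments appears with low degree. Dvir and Edelman \cite{DE17} noticed that this says something about {\em all} functions on $\F_q^n$, because every function is close to one whose degree is a little below the maximum. We use the same two steps in the second part of Theorem~\ref{thm-gaf}, where they appear in nearly their original form. The proof of Theorem~\ref{thm-main} has two analogous steps. There the splitting takes place in a group ring, as in Petrov's version \cite{Pet16} of the CLP argument, and it is enough to lower the degree from $k$ to $k-1$, since then every monomial is visible to some player.

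The closest earlier result is due to Grolmusz \cite{Gro99}. He combined the sampling argument of Bruck and Smolensky \cite{BS92} with his protocol from \cite{Gro94} to show that a function with small Fourier $\ell_1$ norm over $\F_2^n$ is easy for logarithmically many players. That argument does not apply to majority. The norm of majority on $k$ bits is about $2^{k/2}$, sampling squares it, and $k$ players can only afford about $2^k$ samples. Over a large cyclic group the norm of majority is small, but the characters are then complex numbers and not signs.

The new step is to round these complex numbers at random to $p$'th roots of unity, for a fixed prime $p$. Rounding multiplies the number of samples by $\exp(O(k/p^2))$. Splitting lets the players count modulo $p^{\lfloor k/p\rfloor}$, and hence exactly if there are fewer samples than that. (Counting modulo a high prime power is also the idea behind \cite{Yao90,BT94}.) The gain exceeds the loss as soon as $p$ is large enough, and we take $p=11$.

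\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

Let $X = X_1\times\cdots\times X_k$, where $|X_j| \leq 2^b$ for all $j$ and $b \geq 1$. A {\em product function} on $X$ is a function $z(x) = z_1(x_1)\cdots z_k(x_k)$ with $z_j : X_j \to \C$ and $|z_j| \leq 1$ everywhere. We say that $G : X \to \C$ has {\em weight at most} $W$ if it is a finite sum $\sum_i c_i z^{(i)}$ of product functions with $\sum_i |c_i| \leq W$. Weights add when we add functions and multiply when we multiply them. Throughout, we set
$$ p = 11, \qquad \omega = e^{2\pi \sqrt{-1}/p}, \qquad \kappa = 1/\cos(\pi/p).$$
An {\em additive form} is a function $q(x) = q_1(x_1)+\cdots+q_k(x_k)$, where the maps $q_j : X_j \to \Z/p\Z$ are arbitrary.

We first give the splitting step.

\begin{lem}[Splitting lemma]\label{lem-split}
Let $q^{(1)},\ldots,q^{(R)}$ be additive forms on $X$, with $R < p^{\lfloor k/p\rfloor}$. There is a simultaneous protocol, with $4k$ bits per player, from which the referee learns all the numbers
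$$ N_a(x) = |\{ r \,|\, q^{(r)}(x) = a\}|, \qquad a \in \Z/p\Z.$$
The referee does not need to know the forms.
\end{lem}
\begin{proof}
Let $D = \lfloor k/p \rfloor$ and consider the ring $\Lambda = \Z[\tau]/(\tau^p-1,\ p^D)$. Each of its elements is a unique combination of $1,\tau,\ldots,\tau^{p-1}$ with coefficients modulo $p^D$, and so $|\Lambda| = p^{pD} \leq 2^{4k}$. Since $(\tau-1)^p \equiv \tau^p - 1$ modulo $p$, the element $(\tau-1)^p$ is a multiple of $p$ in $\Lambda$. As $k \geq pD$, it follows that $(\tau-1)^k=0$.

Fix an additive form $q$ and put $y_j = \tau^{q_j(x_j)}-1 \in \Lambda$. Each $y_j$ is a multiple of $\tau-1$, hence $y_1\cdots y_k = 0$. Every other monomial in the expansion of $\tau^{q(x)} = \prod_j(1+y_j)$ omits some variable. Grouping the monomials by the first variable they omit gives
$$ \tau^{q(x)} = \sum_{j=1}^k y_1\cdots y_{j-1}\prod_{l>j}(1+y_l).$$
The $j$'th summand does not depend on $x_j$. Player $j$ computes it for each of the $R$ forms and sends the total, which is one element of $\Lambda$. By adding the messages the referee obtains $\sum_r \tau^{q^{(r)}(x)} = \sum_a N_a(x)\tau^a$. This determines each $N_a(x)$ modulo $p^D$, and therefore exactly, because $0 \leq N_a(x) \leq R < p^D$.
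\end{proof}

Next we show that any function of small weight is close to one that the lemma can handle.

\begin{claim}\label{cla-approx}
Let $G$ be a real valued function on $X$ of weight at most $W$, where $W \geq 1$, and let $R = \lceil 13(kb+1)W^2\kappa^{2k}\rceil$. Then there are additive forms $q^{(1)},\ldots,q^{(R)}$ such that, for all $x \in X$,
$$ \left| G(x) - \frac{W\kappa^k}{R}\sum_{r=1}^R \mathrm{Re}\,\omega^{q^{(r)}(x)}\right| \leq \frac13.$$
\end{claim}
\begin{proof}
Write $G = \sum_i c_i z^{(i)}$. By moving the phase of $c_i$ into the first factor of $z^{(i)}$, and adding a multiple of the zero function, we may assume that $c_i \geq 0$ and $\sum_i c_i = W$.

The convex hull of the $p$'th roots of unity contains the disc of radius $1/\kappa$ about the origin. So for every $z \in \C$ with $|z| \leq 1$ there is a random $a \in \Z/p\Z$ with $\E[\omega^a] = z/\kappa$. We now define a random additive form $q$. First pick an index $i$ with probability $c_i/W$. Then, independently for each $j$ and each $u \in X_j$, pick $q_j(u)$ so that $\omega^{q_j(u)}$ has expectation $z^{(i)}_j(u)/\kappa$. By independence, every $x \in X$ satisfies
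$$ \E\big[\omega^{q(x)}\big] = \sum_i \frac{c_i}{W}\cdot\frac{z^{(i)}(x)}{\kappa^k} = \frac{G(x)}{W\kappa^k}.$$
Let $q^{(1)},\ldots,q^{(R)}$ be independent copies of $q$ and let $\delta = 1/(3W\kappa^k)$. For a fixed $x$ the variables $\mathrm{Re}\,\omega^{q^{(r)}(x)}$ lie in $[-1,1]$. By Hoeffding's inequality, their average differs from its mean by more than $\delta$ with probability at most
$$2e^{-R\delta^2/2} \leq 2e^{-13(kb+1)/18} < 2^{-kb}.$$
There are at most $2^{kb}$ inputs, so some choice of the forms is good for all of them.
\end{proof}

Putting the two steps together gives the protocol. We allow an extra input $x_0$ which all $k$ players see and the referee does not. It will hold the inputs of any additional players, who stay silent.

\begin{cor}\label{cor-protocol}
Let $G(x_0,x_1,\ldots,x_k)$ be an integer valued function, and suppose that for every $x_0$ the function $G(x_0,\cdot)$ on $X$ has weight at most $W$, where $W \geq 1$. If
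$$k \geq 20\log(Wb)+100$$
then the referee can compute $G$ from simultaneous messages of $4k$ bits each from players $1,\ldots,k$.
\end{cor}
\begin{proof}
For each value of $x_0$, fix in advance forms $q^{(1)},\ldots,q^{(R)}$ as in Claim~\ref{cla-approx}. We check that $R < p^{\lfloor k/p\rfloor}$. We have $\kappa^2 < 2^{0.12}$ and $p^{1/p} > 2^{0.31}$. Since $k \geq 100$ we also have $k+1 \leq 2^{0.07k}$. Therefore
$$ R \leq 14(k+1)(Wb)^2\, 2^{0.12k} \leq 14(Wb)^2\, 2^{0.19k}, \qquad p^{\lfloor k/p\rfloor} > 2^{0.31k}/11.$$
So it is enough that $2^{0.12k} \geq 154(Wb)^2$, and this follows from the assumption on $k$.

The players run the protocol of Lemma~\ref{lem-split} on the forms that belong to $x_0$. The referee then computes $\frac{W\kappa^k}{R}\sum_a N_a(x)\,\mathrm{Re}\,\omega^a$, which is within $1/3$ of $G$, and rounds it to the nearest integer. None of the referee's actions depend on $x_0$.
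\end{proof}

It remains to bound the weight of a gate, which we do by Fourier expansion.

\begin{claim}\label{cla-fourier}
Let $\Gamma$ be a finite abelian group, and let $w_j : X_j \to \Gamma$ and $\theta : \Gamma \to \{0,1\}$ be any functions. Then $\theta(w_1(x_1)+\cdots+w_k(x_k))$ has weight at most $\sqrt{|\Gamma|}$. If $\Gamma = \Z/M\Z$ and $\theta$ is the indicator of an interval, then it has weight at most $2+\ln M$.
\end{claim}
\begin{proof}
Write $\theta = \sum_\chi \hat\theta(\chi)\chi$, where $\chi$ runs over the characters of $\Gamma$. Each $\chi(\sum_j w_j(x_j)) = \prod_j \chi(w_j(x_j))$ is a product function, so the weight is at most $\sum_\chi|\hat\theta(\chi)|$. Parseval's identity gives $\sum_\chi|\hat\theta(\chi)|^2 \leq 1$, and the first bound follows by Cauchy--Schwarz. For an interval we have $|\hat\theta(0)| \leq 1$, and summing a geometric series shows that for $0<a<M$,
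$$|\hat\theta(a)| \leq \frac{1}{M\sin(\pi a/M)} \leq \frac{1}{2\min(a,M-a)}.$$
These terms add up to at most $1 + \ln M$.
\end{proof}

We will also use the theorem of Muroga, Toda and Takasu \cite{MTT61} that a threshold gate with $s \geq 2$ inputs can be realized with weights and threshold that are integers of absolute value at most $2^{O(s\log s)}$.

\begin{claim}\label{cla-gate}
Consider a symmetric or threshold gate with at most $s$ inputs, each of which is a variable, a negated variable or a constant. For any partition of the variables among the players, the function computed by the gate has weight $O(s^2)$.
\end{claim}
\begin{proof}
A symmetric gate is a function of a sum $\sum_j w_j(x_j) \in \{0,\ldots,s\}$, where $w_j$ counts the ones that come from $x_j$ and the constants are included in $w_1$. We apply Claim~\ref{cla-fourier} with $\Gamma = \Z/(s+1)\Z$. For a threshold gate we use integer weights as above. The weighted sum again has the form $\sum_j w_j(x_j)$, and its values lie among $M = 2^{O(s\log s)}$ consecutive integers. The gate tests whether this sum lies in an interval modulo $M$, so its weight is $O(s\log s)$.
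\end{proof}

The main theorem now follows.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We may discard variables that the circuit does not read, so each player has at most $b=s$ bits on the forehead. Let $G$ be the number of wires into the top gate that carry a one. As the top gate is symmetric, $G$ determines $f$. The function $G$ is a sum of at most $s$ bottom gates. By Claim~\ref{cla-gate} it has weight at most $W = O(s^3)$, and this stays true after fixing any set of variables.

Let $K = \lceil 20\log(Ws)\rceil+100 = O(\log s)$, and choose $C$ so that $K \leq C\log s$. We apply Corollary~\ref{cor-protocol} to the first $K$ players, with $x_0$ consisting of the inputs of all the others. The referee learns $G$, and the total communication is $4K^2 = O(\log^2 s)$.

Finally, $\MAJ\circ\MAJ_t$ has a circuit of this kind with $s \leq 2knt$ wires. The condition $k \geq C\log(2knt)$ follows from $k \geq C'\log(nt)$ for a large enough constant $C'$, which we may rename $C$.
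\end{proof}

\section{Proof of Theorem~\ref{thm-circuits}}

The first part uses the following theorem of Beigel and Tarui \cite{BT94}. For a fixed depth and modulus, an $\ACC$ circuit of size $s$ on inputs $y_1,y_2,\ldots$ computes a function of the form $\phi(P(y))$, where $\phi:\Z\to\{0,1\}$ and $P$ is an integer polynomial of degree $(\log 2s)^{O(1)}$ whose coefficients have absolute values summing to at most $2^{(\log 2s)^{O(1)}}$. The second part adapts Nisan's protocol for a single threshold gate \cite{Nis93}. In both parts, as before, we let only as many players speak as Corollary~\ref{cor-protocol} requires.

\begin{proof}[Proof of Theorem~\ref{thm-circuits}]
For the first part, let $G$ be obtained by substituting the bottom gates into $P$. By Claim~\ref{cla-gate}, and since weights multiply, $G$ has weight $2^{(\log 2s)^{O(1)}}$ under every restriction. The referee learns $G$ by Corollary~\ref{cor-protocol} and outputs $\phi(G)$.

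For the second part, write the top gate as the test $\sum_{i=1}^h a_ig_i \geq 0$. Here $h \leq s+1$, each $g_i$ is a bottom gate or the constant one, and the $a_i$ are integers with $|a_i|<2^L$, where $h \leq L = O(s\log s)$. For $0 \leq c \leq L$ let $Z_c = \sum_i \lfloor a_i/2^c\rfloor g_i$. We need to decide whether $Z_0 \geq 0$. From the definition,
\begin{equation}\label{eq-scales}
|Z_L| \leq h, \qquad 0 \leq Z_c - 2Z_{c+1} \leq h, \qquad 0 \leq Z_0 - 2^cZ_c \leq 2^ch.
\end{equation}

The nonzero numbers among the $Z_c - v$, with $0 \leq c \leq L$ and $v$ an integer in $[-3h,3h]$, have at most $Q = O(L^2h)$ prime divisors in total. The players publicly choose $\ell$ at random among the first $3Q$ primes, so that $\ell = s^{O(1)}$. With probability at least $2/3$ it divides none of these numbers, and we assume this from now on. Then $Z_c \bmod \ell$ reveals whether $|Z_c| \leq 3h$, and if so it reveals $Z_c$. The function $\sum_i (\lfloor a_i/2^c\rfloor \bmod \ell)\, g_i$ has weight $s^{O(1)}$. So by Corollary~\ref{cor-protocol}, with the messages made public, $O(\log s)$ players can find $Z_c \bmod \ell$ for any given $c$ using $O(\log^2 s)$ bits.

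If $|Z_0| \leq h$, the players learn $Z_0$ and are done. Otherwise, since $|Z_L| \leq h$, a binary search with $O(\log s)$ steps finds $c$ with $|Z_c| > h \geq |Z_{c+1}|$. By (\ref{eq-scales}) we have $|Z_c| \leq 3h$, so the players learn $Z_c$. Again by (\ref{eq-scales}), the condition $|Z_c|>h$ forces $Z_0$ to have the same sign as $Z_c$.
\end{proof}

\section{Proof of Theorem~\ref{thm-gaf}}

Write $\Gamma$ as a product of nontrivial cyclic groups and expand each coordinate in binary. This gives elements $g_1,\ldots,g_m \in \Gamma$, with $m \leq 2\log N$, and maps $\beta_c : \Gamma \to \{0,1\}$ such that $u = \sum_c \beta_c(u)g_c$ for all $u \in \Gamma$. For $x \in \Gamma^k$ let $S_c(x) = \sum_j \beta_c(x_j) \in \Z$, so that $x_1+\cdots+x_k = \sum_c S_c(x)g_c$.

Let $\mu_c$ be an integer nearest to the mean of $S_c(x)$ for a uniformly random $x \in \Gamma^k$. We call $x$ {\em typical} if $\sum_c |S_c(x)-\mu_c| \leq 2m\sqrt{k}$. Each $S_c$ is a sum of $k$ independent bits, hence $\E|S_c-\mu_c| \leq (\sqrt{k}+1)/2 \leq \sqrt{k}$. By Markov's inequality, at least half of all $x$ are typical.

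The next claim plays the role of the approximation step of \cite{DE17}. Interpolating only near the mean is a standard device for symmetric functions, see for example \cite{AW15}.

\begin{claim}\label{cla-interp}
For every $F : \Z^m \to \F_2$ there is a multilinear polynomial $P$ over $\F_2$ in the $km$ bits $\beta_c(x_j)$, of degree at most $d = 4m\sqrt{k}$, that agrees with $F(S_1(x),\ldots,S_m(x))$ on all typical $x$.
\end{claim}
\begin{proof}
List the integers as $e_0,e_1,e_2,\ldots = 0,1,-1,2,-2,\ldots$ and note that $a \leq 2|e_a|$. For $a \geq 1$ the numbers $e_0,\ldots,e_{a-1}$ form an interval $\{v_a,\ldots,v_a+a-1\}$. Let $B_a(e) = \binom{e-v_a}{a}$, viewed as an integer valued polynomial in $e$, and let $B_0=1$. Then $B_a$ vanishes at $e_0,\ldots,e_{a-1}$. Also $B_a(e_a) = \pm1$, because $e_a - v_a$ is either $a$ or $-1$.

Let $I$ be the set of vectors $a$ of $m$ nonnegative integers with $\sum_c a_c \leq d$. The $I \times I$ matrix with entries $\prod_c B_{a_c}(e_{a'_c})$ is triangular with respect to the coordinatewise order and has $\pm 1$ on the diagonal, so it is invertible modulo two. Hence some $\F_2$-combination of the functions $\prod_c B_{a_c}(S_c-\mu_c)$, with $a \in I$, equals $F(S_1,\ldots,S_m)$ whenever $(S_c-\mu_c)_c = (e_{a'_c})_c$ for some $a' \in I$. This covers every typical $x$, as there $\sum_c a'_c \leq 2\sum_c|S_c-\mu_c| \leq d$.

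By Vandermonde's identity, $B_a(S_c-\mu_c)$ is an integer combination of the binomials $\binom{S_c}{i}$ with $i \leq a$. Since $\binom{S_c}{i}$ is the $i$'th elementary symmetric polynomial in $\beta_c(x_1),\ldots,\beta_c(x_k)$, our combination is a multilinear polynomial of degree at most $d$.
\end{proof}

The splitting below is that of the protocol for $\F_2^m$ in \cite{BGKL03}, which is a $k$-party form of the argument in \cite{CLP17} and predates it.

\begin{proof}[Proof of Theorem~\ref{thm-gaf}]
For the first statement, let $b = \lceil\log N\rceil$, $W = \sqrt{N}$ and $K = \lceil 20\log(Wb)\rceil+100 = O(\log N)$. Let $x_0$ consist of $A$ and $x_{K+1},\ldots,x_k$. For fixed $x_0$ the output is a Boolean function of $x_1+\cdots+x_K$, so it has weight at most $W$ by Claim~\ref{cla-fourier}. Corollary~\ref{cor-protocol} now gives a protocol with $4K^2$ bits.

For the second statement, a uniformly random shift $r \in \Gamma^k$ makes a given $x+r$ typical with probability at least $1/2$. By a union bound there is a fixed list of $\lfloor k\log N\rfloor+1$ shifts such that, for every $x$, one of them makes $x+r$ typical. For each $r$ on the list, let $P_r$ be the polynomial that Claim~\ref{cla-interp} gives for the function
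$$F_r(S_1,\ldots,S_m) = A\Big(\sum_c S_cg_c - \sum_j r_j\Big).$$
Players $1,\ldots,k$ all see $A$, so they agree on $P_r$. If $x+r$ is typical, then the value of $P_r$ at the bits of $x+r$ is $A(x_1+\cdots+x_k)$.

Each monomial of $P_r$ has degree at most $d/k = 4m/\sqrt{k}$ in the bits of some player, and we assign it to the first such player. Player $j$ adds up the monomials assigned to $j$ and substitutes the bits of $x_l+r_l$ for all $l \neq j$. The result is a multilinear polynomial of degree at most $4m/\sqrt{k}$ in the remaining $m$ variables, and the player sends its coefficients, for every $r$ on the list. Since $k \geq 64$, each such polynomial has at most $2^{H(4/\sqrt{k})m} = N^{O(\log k/\sqrt{k})}$ coefficients, where $H$ is the binary entropy function. Player $0$ sends $x_1,\ldots,x_k$.

The referee chooses a shift $r$ on the list for which $x+r$ is typical, evaluates the $k$ polynomials received for this shift, and outputs their sum. In total the players send $O(k^2\log N)$ polynomials and $k\lceil\log N\rceil$ further bits, which gives the stated bound.
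\end{proof}

\end{document}
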